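\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsfonts,amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\sinc}{\mathrm{sinc}}
\newcommand{\qed}{\nopagebreak\hspace*{\fill}$\square$\par\medskip}

\begin{document}

\begin{center}
{\bf\Large The limit law of the linking number\\[1mm] of two random polygons and applications}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{abstract}
We find the asymptotic distribution of the linking number of two independent closed random walks with $n$ steps in $\R^3$, a question that goes back to Edwards. Divided by $n^{1/4}$, the linking number converges to a mixed Gaussian variable whose conditional variance is a multiple of the intersection local time of two Brownian loops. The steps are symmetric with finite variance, and the result covers Gaussian, equilateral and cubic lattice polygons. We deduce that the probability of a nonzero linking number has a universal limit. The same method gives a central limit theorem for the writhe of an isotropic random polygon.
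\end{abstract}

\section{Introduction}

Let $\mu$ be a symmetric probability measure on $\R^3$ with a finite and nonsingular covariance matrix. A \emph{random polygon} with $n$ edges is the linearly interpolated random walk with step law $\mu$, conditioned to be back at its starting point at time $n$. Our aim is to obtain a limit theorem for the linking number of two independent random polygons.

A linear map with positive determinant preserves linking numbers, so we take the covariance of $\mu$ to be the identity. We assume one of the following conditions.
\begin{itemize}
\item[{\bf (C)}] Some convolution power of $\mu$ has a bounded density. We then set $\Lambda=\R^3$.
\item[{\bf (L)}] The support of $\mu$ generates a lattice $\Lambda$. If the walk has period two, $n$ is even.
\end{itemize}
The standard models are the \emph{Gaussian} polygon, the \emph{equilateral} polygon ($\mu$ is uniform on a sphere) and the \emph{cubic lattice} polygon (simple random walk on $\sqrt3\,\Z^3$).

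Fix $u\in\R^3$ and points $z_n\in\Lambda_u:=u+\Lambda$. Let $X=(X_i)_{i\le n}$ and $Y=(Y_j)_{j\le n}$ be independent random polygons with $X_0=z_n$ and $Y_0=0$. We suppose that the two curves are almost surely disjoint. For Gaussian and equilateral polygons this holds whenever $z_n\ne0$, and on the cubic lattice it holds if $u$ is the center of a cell. We denote by $\Lk_n$ their linking number, and we write $X^n_t=n^{-1/2}X_{nt}$ and $Y^n_t=n^{-1/2}Y_{nt}$ for $t\in[0,1]$. Finally, $g_t$ is the density of the law $\mathscr N(0,tI)$ on $\R^3$. Our main result reads as follows.

\begin{theorem}\label{main}
Suppose that $z_n/\sqrt n\to x\in\R^3$. There is a constant $\sigma\in(0,\infty)$, depending only on $\mu$ and $\Lambda_u$, such that, as $n\to\infty$,
\begin{equation}\label{conv}
\big(X^n,\,Y^n,\,n^{-1/4}\Lk_n\big)\overset{\rm Law}{\longrightarrow}\big(B,\,B',\,\sigma\sqrt{\alpha}\,Z\big)
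\end{equation}
in $C([0,1];\R^3)^2\times\R$. Here $B$ and $B'$ are independent Brownian loops (bridges) of duration one based at $x$ and $0$,
\[
\alpha=\int_0^1\!\!\int_0^1\delta_0(B_s-B'_t)\,ds\,dt
\]
is their intersection local time, and $Z$ is a standard Gaussian variable independent of $(B,B')$. Moreover, the sequence $n^{-1/2}\Lk_n^2$ is uniformly integrable, and its mean converges to
\[
\sigma^2\int_0^1\!\!\int_0^1 g_{s(1-s)+t(1-t)}(x)\,ds\,dt .
\]
\end{theorem}

The constant $\sigma$ is the norm of an orthogonal projection of the Gauss kernel. If $\mu$ is rotation invariant, then, with $\sinc\,y=y^{-1}\sin y$,
\begin{equation}\label{iso}
\sigma^2=\frac1{\pi^2}\int_0^\infty\Big(\int_{\R^3}a_1^2\,\sinc^2(\kappa a_3/2)\,\mu(da)\Big)^2d\kappa .
\end{equation}
For Gaussian and cubic lattice polygons we obtain, respectively,
\begin{equation}\label{values}
\sigma^2=\Big(\frac2\pi\Big)^{3/2}\Big(\log(1+\sqrt2)-\frac{\sqrt2-1}{3}\Big)
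\qquad\text{and}\qquad \sigma^2=\frac{w}{3\sqrt3},
\end{equation}
where $w=1.516\ldots$ is the mean number of visits to the origin of the simple random walk on $\Z^3$.

\medskip
The idea behind the proof comes from the work of Nualart and Zeineddine \cite{NZ} on fractional Brownian motion. They consider sums of odd powers of the increments, with a weight evaluated at the \emph{midpoint} of each increment. This symmetry removes the drift that would dominate a one-sided sum. Freezing the weight on big blocks then yields a conditionally Gaussian limit, driven by a noise independent of the path. The linking number has the same structure, with two time parameters. Let $\xi_i=X_{i+1}-X_i$ and $\eta_j=Y_{j+1}-Y_j$, and let $\beta_{ij}=\frac12(X_i+X_{i+1})-\frac12(Y_j+Y_{j+1})$. The Gauss formula gives
\begin{equation}\label{gauss}
\Lk_n=\sum_{i,j=0}^{n-1}\frac{\det(\beta_{ij},\xi_i,\eta_j)}{4\pi}\int_{[-\frac12,\frac12]^2}\frac{ds\,dt}{|\beta_{ij}+s\xi_i-t\eta_j|^3},
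\end{equation}
and, for fixed $\beta_{ij}$, each term is odd in $\xi_i$ and odd in $\eta_j$.

The weight in (\ref{gauss}) varies on the scale of a single edge and is not integrable at infinity, so the estimates of \cite{NZ}, which rely on Malliavin calculus, are replaced here by martingale arguments. The symmetry is used twice. It first allows us to remove the drift exactly, by adding terms that telescope along closed curves. It then ensures that the new sum has no drift when either polygon is run backwards, and this is how we handle the conditioning. The first step is a two-parameter version of the projection used for antisymmetric functionals of reversible Markov chains \cite{KV,DFGW}, and the second is in the spirit of the forward-backward decomposition of Lyons and Zheng \cite{LZ}.

\medskip
The problem of the distribution of the linking number of random flights was raised by Edwards \cite{Ed} in the statistical mechanics of entangled polymers. Second moments have received much attention. Formulas for curves placed at random positions, of the same form as (\ref{iso}), are due to des Cloizeaux and Ball \cite{dCB} and Duplantier \cite{Du}, and a field-theoretic computation is given in \cite{FKL}. Simulations and scaling arguments can be found in \cite{Ma,PML}. The picture of a linking number built from contacts with random signs, and its relation to an excluded volume interaction, belong to the physics literature; see \cite{BS,IK,Ma}.

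On the rigorous side, limit laws are known for the windings of one random path around a fixed point or curve \cite{Sp1,Be,LY}. For two random curves, Diao \cite{Di} studied the probability that a random link cannot be split, and the mean square linking number was computed in \cite{ABDKS} for polygons with independent vertices. A limit law was found in \cite{EHLN} for the Petaluma model, which is built from random permutations; see the survey \cite{EZ}. We know of no earlier limit law for the linking number in any random walk model. Self-avoiding polygons are not covered by our results.

\medskip
We give two applications. The first concerns the linking number without normalization. It shows, in particular, that the probability of $\{\Lk_n\neq0\}$ has a limit which does not depend on the model.

\begin{prop}\label{prob}
Under the assumptions of Theorem \ref{main}, for every $k\in\Z$, the probability that $\Lk_n=k$ converges to the probability that the loops $B$ and $B'$ are disjoint and have linking number $k$. In particular, if $z_n=o(\sqrt n)$, then $|\Lk_n|\to\infty$ in probability.
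\end{prop}

The second is an application of the method. The \emph{writhe} $\Wr_n$ of $X$ is the Gauss integral of $X$ with itself, that is, the sum (\ref{gauss}) with $Y=X$, where coplanar pairs of edges contribute zero. Simulations indicate that its variance grows linearly for equilateral polygons \cite{PDSAV}. We prove this and identify the limit law.

\begin{theorem}\label{writhe}
Suppose that $\mu$ is rotation invariant and satisfies {\bf (C)}. Then $n^{-1/2}\Wr_n$ converges in law to $\mathscr N(0,\tau^2)$, and its second moment converges to $\tau^2$, where $\tau\in(0,\infty)$ is defined in (\ref{tau}).
\end{theorem}

Section 2 collects the facts we need on random polygons and three preliminary lemmas. Theorem \ref{main} is proved in Section 3, and Section 4 contains the proofs of Proposition \ref{prob} and Theorem \ref{writhe}.

\section{Elements on random polygons and intersection local times}

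We work with two probability measures. Under $P$, the steps $(\xi_i)_{i\ge0}$ and $(\eta_j)_{j\ge0}$ are independent with law $\mu$, and $B,B'$ are independent Brownian motions started at $x$ and $0$. Under $P^\circ$, the processes $X,Y$ are the polygons and $B,B'$ are the loops of Theorem \ref{main}. We set $S_k=\xi_0+\dots+\xi_{k-1}$. Throughout, $n$ is large and constants $C$ do not depend on $n$ or $z_n$.

The measure $dr$ on $\Lambda$ or $\Lambda_u$ is Lebesgue measure in case {\bf (C)}, and counting measure multiplied by the covolume of $\Lambda$ in case {\bf (L)}. Fix $k_0\ge1$ such that, for $k\geq k_0$, the law $\mu^{*k}$ has a bounded continuous density $p_k$ with respect to $dr$. The local limit theorem (\cite[Theorem 19.1]{BR}, \cite[Section 7]{Sp2}) states that $k^{3/2}p_k(r)-g_1(r/\sqrt k)\to0$ uniformly in $r\in\Lambda$. When the period is two, this holds with $2g_1$ on the parity class reached at time $k$, and $p_k$ vanishes on the other class. In all cases,
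\begin{equation}\label{llt}
\|p_k\|_\infty\le Ck^{-3/2},\qquad
\lim_{k\to\infty}\sup_{r\in\Lambda}\Big|\frac{k^{3/2}}2\big(p_k+p_{k+1}\big)(r)-g_1\Big(\frac r{\sqrt k}\Big)\Big|=0 .
\end{equation}
Hence, for every $R>0$ and all $k\ge0$,
\begin{equation}\label{ball}
\sup_{y\in\R^3}P(|S_k-y|\le R)\le C_R(1+k)^{-3/2}.
\end{equation}

The law of the edges of a polygon is the weak limit, as $\varepsilon\downarrow0$, of their law under $P(\,\cdot\mid|S_n|<\varepsilon)$. To see that it exists, weight $P$ by a product of bounded functions of the two halves of the walk. The density of $S_n$ is then a convolution of two $L^2$ functions, so it is continuous. The following properties are immediate from the definition.
\begin{itemize}
\item[(P1)] For $k\le n-k_0$, the law of $(\xi_0,\dots,\xi_{k-1})$ under $P^\circ$ has density $p_{n-k}(S_k)/p_n(0)$ with respect to $\mu^{\otimes k}$. This density is at most $C(n/(n-k))^{3/2}$.
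\item[(P2)] The edges are exchangeable, and $(X_{n-i})_{i\le n}$ has the same law as $(X_i)_{i\le n}$.
\end{itemize}
For $t<1$, the law of the loop $B$ on $[0,t]$ has density $g_{1-t}(B_t-B_0)/g_1(0)$ with respect to that of Brownian motion. By (P1), the local limit theorem and Donsker's theorem, $(X^n,Y^n)$ converges in law to $(B,B')$ under $P^\circ$ on every such interval. By (P2), the convergence holds on $[0,1]$.

For continuous paths $\omega,\omega'$ and $\delta>0$, put
\[
\alpha_{\delta,t}(\omega,\omega')=\int_0^t\!\!\int_0^tg_\delta(\omega_s-\omega'_{s'})\,ds\,ds' .
\]
This is a bounded Lipschitz functional for the uniform norm. Under $P$, the occupation measure of $B_s-B'_{s'}$ on $[0,t]^2$ has a continuous density, and $\alpha_{\delta,t}(B,B')$ converges in $L^2$, as $\delta\downarrow0$, to the value $\alpha_t$ of this density at the origin (see \cite{GHR} and \cite[Chapter 2]{Ch}). Under $P^\circ$, absolute continuity defines $\alpha_t$ for $t<1$, and $\alpha$ is the increasing limit of $\alpha_t$ as $t\uparrow1$. It follows that
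\begin{equation}\label{mean}
E^\circ[\alpha]=\int_0^1\!\!\int_0^1g_{s(1-s)+t(1-t)}(x)\,ds\,dt<\infty .
\end{equation}

\subsection{Preliminary results}

Fix $R>0$. We will use the notation
\[
\chi_{ij}=\one_{\{|X_i-Y_j|\le R\}},\qquad \nu_i=\sum_{j\ge0}\chi_{ij},\qquad \FF_i=\sigma(Y,\xi_0,\dots,\xi_{i-1}).
\]

\begin{lemma}\label{contacts}
We have $E[\nu_i]\le E[\nu_i^4]\le C(1+i)^{-1/2}$ and
\begin{equation}\label{two}
E[\chi_{ij}\chi_{i'j'}]\le C\,(1+i\wedge i'+j\wedge j')^{-3/2}\,(1+|i-i'|+|j-j'|)^{-3/2}.
\end{equation}
Consequently, for all integers $m,N\ge1$,
\begin{equation}\label{band}
\sum_{i,i'<N,\ |i-i'|\le m}E[\nu_i\nu_{i'}]\le C\sqrt{Nm}.
\end{equation}
The same bounds hold when the roles of the two walks are exchanged.
\end{lemma}

\noindent{\it Proof.}
By the symmetry of $\mu$, the vector $X_i-Y_j-z_n$ has the law of $S_{i+j}$. For $j_1\le\dots\le j_4$, the Markov property of $Y$ and (\ref{ball}) give
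\[
E[\chi_{ij_1}\cdots\chi_{ij_4}]\le C(1+i+j_1)^{-3/2}\prod_{l=1}^3(1+j_{l+1}-j_l)^{-3/2},
\]
and the first claim follows by summation.

If $\chi_{ij}\chi_{i'j'}=1$, then $(X_i-X_{i'})-(Y_j-Y_{j'})$, which has the law of $S_{|i-i'|+|j-j'|}$, has norm at most $2R$. Moreover, $X_{i\wedge i'}-Y_{j\wedge j'}$ must lie in a ball of radius $R$ determined by these $|i-i'|+|j-j'|$ steps, and it is independent of them. Two applications of (\ref{ball}) prove (\ref{two}), and summing (\ref{two}) gives (\ref{band}).
\qed

The next lemma is a law of large numbers for contacts. For the number of intersections of lattice walks, results of this kind go back to Le Gall \cite{LG}.

\begin{lemma}\label{lln}
Let $H$ be a bounded Borel function on $\Lambda_u\times\Lambda^{L+2}$ which vanishes when its first argument has norm larger than $R$. Set
\begin{gather*}
H_{ij}=H(X_i-Y_j,\xi_i,\eta_j,\dots,\eta_{j+L}),\\
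h(r)=E[H(r,\xi_0,\eta_0,\dots,\eta_L)],\qquad c(H)=\int_{\Lambda_u}h(r)\,dr .
\end{gather*}
Then, for $t\in(0,1]$ and $N=\lfloor nt\rfloor$,
\[
\lim_{\delta\downarrow0}\limsup_{n\to\infty}E\Big|n^{-1/2}\sum_{i,j<N}H_{ij}-c(H)\,\alpha_{\delta,t}(X^n,Y^n)\Big|=0 .
\]
\end{lemma}

\noindent{\it Proof.}
Let $H'_{ij}=E[H_{ij}\mid X,\eta_0,\dots,\eta_{j-1}]$. The variables $H_{ij}-H'_{ij}$ are orthogonal when their second indices differ by more than $L$. The variables $H'_{ij}-h(X_i-Y_j)$ are orthogonal when their first indices differ. Both are bounded by $C\chi_{ij}$, so by (\ref{band}) their sums have second moments $O(\sqrt n)$. It is therefore enough to study $\sum_{i<N}V_i$, where $V_i=\sum_{j<N}h(X_i-Y_j)$. Note that $V_i$ is $\FF_i$-measurable and $|V_i|\le C\nu_i$.

Let $\delta<1$, $m=\lfloor\delta n\rfloor$ and $\ell\in\{m,m+1\}$. By Lemma \ref{contacts},
\begin{equation}\label{shift}
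E\Big|\sum_{i<N}V_i-\sum_{i<N}V_{i+\ell}\Big|\le C\sqrt\ell .
\end{equation}
Divide $\{0,\dots,N-1\}$ into consecutive big blocks of length $\ell$, the last one possibly shorter. For a block $I$, put $\Delta_I=\sum_{i\in I}(V_{i+\ell}-E[V_{i+\ell}\mid\FF_i])$. These variables are orthogonal for distinct blocks that are not adjacent. If $v_i=E[\nu_{i+\ell}\mid\FF_i]$, then
\[
\Big\|\sum_{i\in I}v_i\Big\|_2^2\le2E\Big[\sum_{i\in I}\nu_{i+\ell}\sum_{i'\in I,\,i'\le i}v_{i'}\Big]\le2\Big\|\sum_{i\in I}\nu_{i+\ell}\Big\|_2\Big\|\sum_{i\in I}v_i\Big\|_2 .
\]
Thus $\|\Delta_I\|_2\le C\|\sum_{i\in I}\nu_{i+\ell}\|_2$, and (\ref{band}) yields
\begin{equation}\label{blocks}
E\Big[\Big(\sum_I\Delta_I\Big)^2\Big]\le3\sum_IE[\Delta_I^2]\le C\sqrt{n\ell}.
\end{equation}
We have $E[V_{i+\ell}\mid\FF_i]=\sum_{j<N}(p_\ell*h)(X_i-Y_j)$. By (\ref{llt}), for fixed $\delta$ and uniformly in $r$,
\[
\tfrac12(p_m+p_{m+1})*h(r)=c(H)\,n^{-3/2}g_\delta(r/\sqrt n)+o(n^{-3/2}).
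\]
Averaging over the two values of $\ell$, we deduce from (\ref{shift}) and (\ref{blocks}) that
\[
\limsup_{n\to\infty}E\Big|n^{-1/2}\sum_{i<N}V_i-\frac{c(H)}{n^2}\sum_{i,j<N}g_\delta\big(X^n_{i/n}-Y^n_{j/n}\big)\Big|\le C\delta^{1/4}.
\]
Since $g_\delta$ is bounded and Lipschitz, the last Riemann sum differs from $c(H)\alpha_{\delta,t}(X^n,Y^n)$ by $O(n^{-1/2})$ in $L^1$.
\qed

\begin{lemma}\label{support}
Under $P^\circ$, we have $\alpha>0$ almost surely on the event that $B$ and $B'$ intersect.
\end{lemma}

\noindent{\it Proof.}
A loop visits all its points at times in $[0,1)$. By absolute continuity, it suffices to show under $P$, for fixed $t<1$, that on $A=\{\alpha_t=0\}$ there are almost surely no $s,s'<t$ with $B_s=B'_{s'}$.

Let $q_h(y)$ be the probability that $\alpha_h=0$ when $B_0-B'_0=y$. By scaling, $q_h(0)$ does not depend on $h$. It is less than one, so it vanishes by Blumenthal's zero-one law. The continuity of the occupation density then gives $q_h(y)\to0$ as $y\to0$. For $s,s'\le t-h$, the Markov property implies
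\[
\pi(s,s'):=P\big(A\mid B|_{[0,s]},B'|_{[0,s']}\big)\le q_h(B_s-B'_{s'}).
\]
Hence the infimum of $\pi$ over rational pairs is zero if the paths meet at times less than $t$.

Now let $\GG_s=\sigma(B|_{[0,s]},B')$ and $\GG'_{s'}=\sigma(B,B'|_{[0,s']})$, and let $W$ be the infimum of $P(A\mid\GG'_{s'})$ over rational $s'$. By independence,
\[
\pi(s,s')=E\big[P(A\mid\GG'_{s'})\mid\GG_s\big]\ge E[W\mid\GG_s].
\]
A bounded nonnegative martingale almost surely has a positive infimum on the event that its terminal value is positive. Therefore $W>0$ on $A$, and $\inf_sE[W\mid\GG_s]>0$ on $\{W>0\}$. Thus the infimum of $\pi$ is positive on $A$.
\qed

\section{Proof of Theorem \ref{main}}

Let $\HH=L^2(\Lambda_u\times\Lambda\times\Lambda,\,dr\,\mu(da)\,\mu(db))$, with norm $\|\cdot\|$. For a kernel $F$ we write
\begin{gather*}
F_{ij}=F(X_i-Y_j,\xi_i,\eta_j),\\
M_1F(r,b)=\int F(r,a,b)\,\mu(da),\qquad M_2F(r,a)=\int F(r,a,b)\,\mu(db).
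\end{gather*}
We regard $M_1$ and $M_2$ as commuting orthogonal projections of $\HH$. We call $F$ \emph{centered} if $M_1F=M_2F=0$, and \emph{odd} if
\begin{equation}\label{odd}
F(r+a,-a,b)=F(r-b,a,-b)=-F(r,a,b).
\end{equation}
This means that $F$ is odd in $a$ and in $b$ when the difference of midpoints $\beta=r+\frac12(a-b)$ is held fixed. The two changes of variables in (\ref{odd}) are commuting involutions that preserve the measure. So the odd kernels form a closed subspace $\HH_o$, and we always represent its elements by Borel functions satisfying (\ref{odd}) everywhere. Finally, set
\[
i^*=\min(i,n-1-i),\qquad I_n=\{(i,j):0\le i,j<n,\ i^*+j^*\ge k_0\},
\]
and $\Phi_n(F)=n^{-1/4}\sum_{(i,j)\in I_n}F_{ij}$. At most $4k_0^2$ pairs are left out of $I_n$. The theorem will follow from two statements.

\medskip\noindent
{\bf (A)} {\it Removal of the drift.} There is an odd centered kernel $K\in\HH$ such that
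\[
E^\circ\big[(\Lk_n-n^{1/4}\Phi_n(K))^2\big]\le C .
\]

\noindent
{\bf (B)} {\it Limit theorem for odd centered kernels.} If $F\in\HH$ is odd and centered, then under $P^\circ$ the triple $(X^n,Y^n,\Phi_n(F))$ converges in law to $(B,B',\|F\|\sqrt\alpha\,Z)$, and $\Phi_n(F)^2$ is uniformly integrable.

\medskip
Together with (\ref{mean}), they give Theorem \ref{main} with $\sigma=\|K\|$, once we know that $K\ne0$. We proceed in six steps.

\subsubsection*{Step 1: The Gauss kernel}

Define
\[
G(r,a,b)=\frac1{4\pi}\int_0^1\!\!\int_0^1\frac{(r+sa-tb)\cdot(a\times b)}{|r+sa-tb|^3}\,ds\,dt,
\]
with $G=0$ when $\det(r,a,b)=0$. Formula (\ref{gauss}) reads $\Lk_n=\sum_{i,j<n}G_{ij}$, and $G$ is odd. The number $4\pi|G|$ is the solid angle of a parallelogram seen from the origin, so $|G|\le1/2$. If $|a|,|b|\le1$, we deduce that $|G(r,a,b)|\le C(1+|r|)^{-2}$. The translates of this function are bounded in $L^2(\Lambda_u)$. Cutting two arbitrary edges into pieces of length at most one, we obtain
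\[
\|G(\cdot,a,b)\|_{L^2(\Lambda_u)}\le C(1+|a|)(1+|b|).
\]
Since $\mu$ has a finite second moment, $G\in\HH_o$.

\subsubsection*{Step 2: Second moment estimates}

Under $P$, if $i+j\ge k_0$, the vector $X_i-Y_j$ has density $p_{i+j}(\cdot-z_n)$ and is independent of $(\xi_i,\eta_j)$. Hence $E[F_{ij}^2]\le C\|F\|^2(i+j)^{-3/2}$ for every $F\in\HH$. If $F$ is centered, these variables are orthogonal. Indeed, for $i'<i$ the variable $F_{i'j'}$ is $\FF_i$-measurable while $E[F_{ij}\mid\FF_i]=0$, and the case $j'<j$ is symmetric. So, for any finite set $J$ of pairs with $i+j\ge k_0$,
\begin{equation}\label{free}
E\Big[\Big(\sum_{(i,j)\in J}F_{ij}\Big)^2\Big]\le C\|F\|^2\sum_{(i,j)\in J}(i+j)^{-3/2}.
\end{equation}

We claim that, if $F$ is odd and centered and $J\subset I_n$, then
\begin{equation}\label{closed}
E^\circ\Big[\Big(\sum_{(i,j)\in J}F_{ij}\Big)^2\Big]\le C\|F\|^2\sum_{(i,j)\in J}(i^*+j^*)^{-3/2}.
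\end{equation}
Split $J$ into four parts, according to whether $i^*=i$ and whether $j^*=j$. The part where both equalities hold involves only the first $\lceil n/2\rceil$ edges of each polygon, and it is bounded by (P1) and (\ref{free}). If $i^*\ne i$, consider the reversed polygon $\widetilde X_l=X_{n-l}$, with edges $\widetilde\xi_l=-\xi_{n-1-l}$. By (\ref{odd}),
\[
F(X_i-Y_j,\xi_i,\eta_j)=-F(X_{i+1}-Y_j,-\xi_i,\eta_j)=-F(\widetilde X_{i^*}-Y_j,\widetilde\xi_{i^*},\eta_j).
\]
The same can be done with $Y$. By (P2), the other three parts reduce to the first one, which proves (\ref{closed}). When $J$ is a single pair no orthogonality is needed, and (\ref{closed}) holds for every $F\in\HH_o$.

\subsubsection*{Step 3: Proof of (A)}

For functions $f$ on $\Lambda_u\times\Lambda$, define
\[
\nabla_1f(r,a,b)=f(r+a,b)-f(r,b),\qquad\nabla_2f(r,a,b)=f(r-b,a)-f(r,a),
\]
and set $T_l=I+\frac12\nabla_lM_l$ for $l=1,2$. These operators act both on $\HH$ and on bounded Borel kernels, and they preserve (\ref{odd}). They commute, because $T_1$ consists of an average in $a$ and a translation of $r$ by $a$, while $T_2$ consists of an average in $b$ and a translation of $r$ by $-b$.

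If $F'\in\HH_o$, the changes of variables in (\ref{odd}) give $\langle\nabla_lf,F'\rangle=-2\langle f,M_lF'\rangle$. Therefore
\[
\langle T_lF,F'\rangle=\langle F,F'\rangle-\langle M_lF,M_lF'\rangle,\qquad F,F'\in\HH_o .
\]
Thus, on $\HH_o$, the operator $T_l$ is self-adjoint, $0\le T_l\le I$, and its fixed points are the kernels with $M_lF=0$. By the spectral theorem, $T_l^q$ converges strongly to the orthogonal projection onto these fixed points. Consequently,
\[
K_q:=T_1^qT_2^qG\longrightarrow K\quad\text{in }\HH\text{ as }q\to\infty,
\]
where $K$ is the orthogonal projection of $G$ onto the space of odd centered kernels.

For closed polygons, the sums $\sum_{i<n}(\nabla_1f)_{ij}$ and $\sum_{j<n}(\nabla_2f)_{ij}$ telescope to zero. Hence, for every $q$,
\begin{equation}\label{gauge}
\Lk_n=\sum_{i,j<n}(K_q)_{ij}.
\end{equation}
By Step 2, for fixed $n$ and $(i,j)\in I_n$, the variable $(K_q)_{ij}$ converges to $K_{ij}$ in $L^2(P^\circ)$. It remains to bound the terms with $(i,j)\notin I_n$, uniformly in $q$ and $n$.

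Let $Q$ denote convolution with $\mu$ in the variable $r$, and let $\overline Q=\frac12(I+Q)$. These operators commute with $\nabla_l$ and $M_l$. Since $M_l\nabla_l=Q-I$, we have $M_lT_l=\overline QM_l$, so that $T_l^{q+1}-T_l^q=\frac12\nabla_l\overline Q^{\,q}M_l$. Summing,
\[
(I-Q)T_l^q=I-Q+\nabla_l(I-\overline Q^{\,q})M_l .
\]
This operator has norm at most $6$ for the supremum norm. Hence $|(I-Q)^2K_q|\le18$ everywhere. On the other hand, by the Cauchy--Schwarz inequality,
\[
\sup_r|Q^{k_0}K_q(r,a,b)|\le\|p_{k_0}\|_{L^2(\Lambda)}\|K_q(\cdot,a,b)\|_{L^2(\Lambda_u)}.
\]
There are polynomials $\varphi,\psi$ such that $\varphi(y)(1-y)^2+\psi(y)y^{k_0}=1$. Substituting $Q$ for $y$ and applying the result to $K_q$, we get
\[
\sup_r|K_q(r,a,b)|\le C\big(1+\|K_q(\cdot,a,b)\|_{L^2(\Lambda_u)}\big).
\]
By (P1) and (P2), the law of $(\xi_i,\eta_j)$ under $P^\circ$ is at most $C\mu\otimes\mu$. Therefore $E^\circ[(K_q)_{ij}^2]\le C(1+\|G\|^2)$ for all $i,j,q$. Letting $q\to\infty$ in (\ref{gauge}) proves {\bf (A)}.

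\subsubsection*{Step 4: A limit theorem for free walks}

Fix $t\in(0,1]$ and $N=\lfloor nt\rfloor$. For a centered kernel $F\in\HH$, not necessarily odd, put
\[
\Phi_{n,t}(F)=n^{-1/4}\sum_{i,j<N,\ i+j\ge k_0}F_{ij}.
\]
We show that, under $P$, the sequence $\Phi_{n,t}(F)^2$ is uniformly integrable and
\begin{equation}\label{freeclt}
\big(X^n,Y^n,\Phi_{n,t}(F)\big)\overset{\rm Law}{\longrightarrow}\big(B,B',\|F\|\sqrt{\alpha_t}\,Z\big).
\end{equation}

By (\ref{free}), $\|\Phi_{n,t}(F)\|_2\le C\|F\|$. The kernels $(I-M_1)(I-M_2)(F\one_{\{|r|\le R,\,|F|\le R\}})$ converge to $F$ in $\HH$ as $R\to\infty$. So we may assume that $F$ is bounded, is centered at every point, and vanishes for $|r|>R$. The terms with $i+j<k_0$ are then negligible, and we can replace $\Phi_{n,t}(F)$ by $\sum_{i<N}D_i$, where
\[
D_i=n^{-1/4}\sum_{j<N}F_{ij}.
\]
The variable $D_i$ is $\FF_{i+1}$-measurable, $E[D_i\mid\FF_i]=0$ and $|D_i|\le Cn^{-1/4}\nu_i$. By Lemma \ref{contacts},
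\begin{equation}\label{max}
E\big[\max_{i<N}D_i^4\big]\le Cn^{-1/2}.
\end{equation}

\noindent{\it Uniform integrability.} Let $\Sigma_n=\sum_{i<N}D_i^2$. Given $X$, the vectors $(F_{ij})_{i<N}$ are martingale differences in $j$. Burkholder's inequality, applied first in $\R$ and then in Hilbert space, together with (\ref{band}), gives
\[
E\Big[\Big(\sum_{i<N}D_i\Big)^4\Big]\le CE[\Sigma_n^2]\le\frac CnE\Big[\Big(\sum_{i,j<N}F_{ij}^2\Big)^2\Big]\le C .
\]

\noindent{\it Quadratic variation.} We expand
\[
\Sigma_n=n^{-1/2}\sum_{i,j<N}F_{ij}^2+2n^{-1/2}\sum_{l\ge1}\ \sum_{i<N,\ j<N-l}F_{ij}F_{i,j+l}.
\]
By (\ref{two}), the terms with $l>L$ contribute at most $CL^{-1/2}$ in $L^1$. For fixed $l\ge1$, extending the sum to $j<N$ costs $O(n^{-1/2})$ in $L^1$. We can then apply Lemma \ref{lln} to
\[
H(r,a,b_0,\dots,b_l)=F(r,a,b_0)\,F(r-b_0-\dots-b_{l-1},a,b_l).
\]
Integrating in $b_l$ shows that $c(H)=0$. For $H=F^2$ we have $c(H)=\|F\|^2$. Hence
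\begin{equation}\label{qv}
\lim_{\delta\downarrow0}\limsup_{n\to\infty}E\big|\Sigma_n-\|F\|^2\alpha_{\delta,t}(X^n,Y^n)\big|=0 .
\end{equation}

\noindent{\it Identification of the limit.} We use the product martingale of McLeish \cite{Mc}. Fix $\lambda\in\R$ and $\kappa>0$, write $\ii=\sqrt{-1}$, and set
\[
\widetilde D_i=D_i\one_{\{\sum_{l<i}D_l^2\le\kappa\}},\qquad\Theta_k=\prod_{i<k}(1+\ii\lambda\widetilde D_i).
\]
Then $\Theta$ is an $(\FF_k)$-martingale with $\Theta_0=1$, and
\[
|\Theta_N|^2\le e^{\lambda^2\kappa}\big(1+\lambda^2\max_{i<N}D_i^2\big),\qquad|\Theta_{i+1}-\Theta_i|\le|\lambda|e^{\lambda^2\kappa/2}|D_i| .
\]
In particular, $\Theta_N$ is bounded in $L^2$. Let $\Gamma$ be a bounded Lipschitz functional of two paths, and $\Gamma_i=E[\Gamma(X^n,Y^n)\mid\FF_i]$. Replacing $\xi_i$ by $\xi_i'$ moves $X^n$ by at most $n^{-1/2}|\xi_i-\xi'_i|$, so $|\Gamma_{i+1}-\Gamma_i|\le Cn^{-1/2}(1+|\xi_i|)$. Since $\xi_i$ is independent of $\nu_i$,
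\begin{equation}\label{indep}
\begin{split}
\big|E[\Gamma(X^n,Y^n)(\Theta_N-1)]\big|&=\Big|\sum_{i<N}E[(\Gamma_{i+1}-\Gamma_i)(\Theta_{i+1}-\Theta_i)]\Big|\\
&\le Cn^{-3/4}\sum_{i<N}E[\nu_i]\le Cn^{-1/4}.
\end{split}
\end{equation}
We have $e^{\ii y}=(1+\ii y)\exp(-y^2/2+O(|y|^3))$ as $y\to0$, and $\sum_{i<N}\widetilde D_i^2$ differs from $\kappa\wedge\Sigma_n$ by at most $\max_iD_i^2$. By (\ref{max}),
\[
\exp\Big(\ii\lambda\sum_{i<N}\widetilde D_i\Big)-\Theta_N\exp\Big(-\frac{\lambda^2}2(\kappa\wedge\Sigma_n)\Big)\longrightarrow0
\]
in probability, and also in $L^1$ because the left side is bounded in $L^2$.

Let $\Psi$ be a bounded Lipschitz functional. By (\ref{qv}) and the Cauchy--Schwarz inequality, we can replace $\Sigma_n$ above by $\|F\|^2\alpha_{\delta,t}(X^n,Y^n)$, with an $L^1$ error that vanishes as $n\to\infty$ and then $\delta\downarrow0$. We apply (\ref{indep}) to $\Gamma=\Psi\exp(-\frac{\lambda^2}2(\kappa\wedge\|F\|^2\alpha_{\delta,t}))$, use Donsker's theorem, and let $\delta\downarrow0$. This gives
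\[
\lim_{n\to\infty}E\Big[\Psi(X^n,Y^n)\,e^{\ii\lambda\sum_{i<N}\widetilde D_i}\Big]=E\Big[\Psi(B,B')\,e^{-\frac{\lambda^2}2(\kappa\wedge\|F\|^2\alpha_t)}\Big].
\]
Finally, $\sum\widetilde D_i\ne\sum D_i$ has probability at most $P(\Sigma_n>\kappa)\le C/\kappa$. Letting $\kappa\to\infty$, and noting that the triples in (\ref{freeclt}) are tight, we obtain (\ref{freeclt}).

\subsubsection*{Step 5: Proof of (B)}

Let $F$ be odd and centered, and let $t<1$. By (P1), the law of the first $N$ edges of the two polygons has density
\[
\frac{p_{n-N}(X_N-X_0)\,p_{n-N}(Y_N)}{p_n(0)^2}
=\frac{g_{1-t}(X^n_{N/n}-X^n_0)\,g_{1-t}(Y^n_{N/n})}{g_1(0)^2}+o(1)
\]
with respect to their law under $P$, where the error is uniform by the local limit theorem. The main term is a bounded continuous function of the paths stopped at time $N/n$, and the same function is the density of the two Brownian loops on $[0,t]$. So Step 4 implies that, under $P^\circ$,
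\[
\big(X^n_{\cdot\wedge N/n},\,Y^n_{\cdot\wedge N/n},\,\Phi_{n,t}(F)\big)\overset{\rm Law}{\longrightarrow}\big(B_{\cdot\wedge t},\,B'_{\cdot\wedge t},\,\|F\|\sqrt{\alpha_t}\,Z\big),
\]
and that $\Phi_{n,t}(F)^2$ is uniformly integrable.

When $n-N\ge k_0$, the difference $\Phi_n(F)-\Phi_{n,t}(F)$ is a sum over pairs of $I_n$ for which $i^*<n-N$ or $j^*<n-N$. By (\ref{closed}),
\[
\limsup_{n\to\infty}E^\circ\big[(\Phi_n(F)-\Phi_{n,t}(F))^2\big]\le C\|F\|^2\sqrt{1-t},
\]
with $C$ independent of $t$. We let $t\uparrow1$. Since $(X^n,Y^n)$ is tight under $P^\circ$ and $\alpha_t\uparrow\alpha$, statement {\bf (B)} follows.

\subsubsection*{Step 6: The constant $\sigma$}

\noindent{\it Positivity.} Write $\Lk_n(z)$ for the Gauss sum when $X$ is translated so as to start at $z\in\Lambda_u$. By (\ref{gauge}), the Cauchy--Schwarz inequality and the translation invariance of $dz$,
\[
\int_{\Lambda_u}E^\circ[\Lk_n(z)^2]\,dz\le n^2\sum_{i,j<n}E^\circ\big[\|K_q(\cdot,\xi_i,\eta_j)\|^2_{L^2(\Lambda_u)}\big]\le Cn^4\|K_q\|^2 .
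\]
If $K=0$, the left side vanishes for every large $n$. Now take two disjoint loops $\omega,\omega'$ with linking number one and $\omega'_0=0$. The Brownian bridge has full support. So, for every $\varepsilon>0$ and large $n$, with positive probability $X^n-X^n_0$ is within $\varepsilon$ of $\omega-\omega_0$ and $Y^n$ is within $\varepsilon$ of $\omega'$. If $\varepsilon$ is small, then on this event $\Lk_n(z)=1$ whenever $|z/\sqrt n-\omega_0|<\varepsilon$, by homotopy invariance. These $z$ form a set of positive measure, so $K\neq0$. This completes the proof of Theorem \ref{main}.

\medskip
\noindent{\it Rotation invariant steps.} In this case $\mu$ is also invariant under reflections. Reflecting $a$ in a plane through the origin that contains $r$ and $b$ changes the sign of $G(r,a,b)$. Hence $M_1G=0$ everywhere, likewise $M_2G=0$, and $K=G$. The Fourier transform of $y/(4\pi|y|^3)$ is $-\ii k/|k|^2$, so
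\[
|\widehat G(k,a,b)|=\frac{|k\cdot(a\times b)|}{|k|^2}\,\big|\sinc(k\cdot a/2)\,\sinc(k\cdot b/2)\big| .
\]
For $k=\kappa e_3$, the mean square of this expression is $2\kappa^{-2}A(\kappa)^2$, where $A(\kappa)$ is the inner integral in (\ref{iso}). Plancherel's formula gives (\ref{iso}). In the Gaussian case, $A(\kappa)=2\int_0^1(1-s)e^{-\kappa^2s^2/2}ds$, so
\[
\sigma^2=\Big(\frac2\pi\Big)^{3/2}\int_0^1\!\!\int_0^1\frac{(1-s)(1-t)}{\sqrt{s^2+t^2}}\,ds\,dt,
\]
which is the first value in (\ref{values}).

\medskip
\noindent{\it The cubic lattice.} We compute on $\Z^3$ with counting measure and multiply by the covolume $3^{3/2}$ at the end. View $K(\cdot,e_c,e_d)$ as a function of the difference of midpoints, and let $\widehat K(k)$ be the $3\times3$ matrix of the Fourier transforms of these functions. Put $v=(2\sin(k_c/2))_{c\le3}$. Centering means that $v^T\widehat K=0$ and $\widehat Kv=0$.

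On a lattice $K_q\to K$ pointwise, so the sum of $K$ over the edges of any two closed lattice paths is their linking number. We apply this to the boundaries of two unit squares. Summing over such boundaries applies the map $v\times\cdot$ to the rows and to the columns of $\widehat K$, and thus multiplies its Hilbert--Schmidt norm by $|v|^2$. On the other hand, two squares are linked only if they have different normal directions and their centers differ by $\pm e_c/2$, where $c$ is the third direction. The two positions give opposite linking numbers $\pm1$, with a Fourier transform of modulus $|v_c|$. Hence $|v|^4\|\widehat K\|_{HS}^2=2|v|^2$. Since $|v|^2=6(1-\frac13\sum_c\cos k_c)$,
\[
\sigma^2=3^{3/2}\cdot\frac4{36}\int_{[-\pi,\pi]^3}\frac2{|v|^2}\,\frac{dk}{(2\pi)^3}=\frac{w}{3\sqrt3}.
\]
\qed

\section{Applications}

\subsection{The linking probability}

\noindent{\it Proof of Proposition \ref{prob}.}
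By Skorohod's representation theorem, we may suppose that (\ref{conv}) holds almost surely. The third coordinate is still $n^{-1/4}$ times the linking number of $X^n$ and $Y^n$, since this is a measurable function of the two paths.

The pairs of disjoint loops form an open set for the uniform norm, and the linking number is locally constant on this set. So, if $B$ and $B'$ are disjoint, $\Lk_n$ is eventually equal to their linking number. If they intersect, then $\sigma\sqrt\alpha\,Z\ne0$ almost surely by Lemma \ref{support}, and $|\Lk_n|\to\infty$. The first claim follows by dominated convergence. When $x=0$, the two loops have the same base point, which gives the second claim.
\qed

\subsection{The writhe of a random polygon}

\noindent{\it Proof of Theorem \ref{writhe}.}
Since $G(-r,b,a)=G(r,a,b)$, we have $\Wr_n=2\sum_{j<i<n}W_{ij}$, where, by (\ref{odd}),
\[
W_{ij}=G(X_i-X_j,\xi_i,\xi_j)=-G(\xi_{j+1}+\dots+\xi_{i-1},\,\xi_i,\,-\xi_j).
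\]

\subsubsection*{Step 1: Orthogonality}

We saw in Section 3 that $M_1G=M_2G=0$ everywhere. Hence, under $P$, the variable $W_{ij}$ has mean zero with respect to its last edge $\xi_i$, and also with respect to its first edge $\xi_j$, when all the other edges are fixed. Two distinct pairs differ in their last or in their first index, so the $W_{ij}$ are orthogonal. Their variances are $\gamma_{i-j-1}$, where
\[
\gamma_l=E[G(S_l,\eta_0,\eta_1)^2]\le C(1+l)^{-3/2}
\]
by (\ref{llt}), because $G$ is bounded and belongs to $\HH$. We have $\gamma_0=0$ and $\gamma_l>0$ for $l\ge1$. Set
\begin{equation}\label{tau}
\tau^2=4\sum_{l\ge1}\gamma_l .
\end{equation}

Let $d(i,j)$ be the distance in $\Z/n\Z$. We claim that, for every set $J$ of pairs $j<i<n$,
\begin{equation}\label{wclosed}
E^\circ\Big[\Big(\sum_{(i,j)\in J}W_{ij}\Big)^2\Big]\le C\sum_{(i,j)\in J}d(i,j)^{-3/2}.
\end{equation}
Indeed, cut the polygon into three arcs of at most $\lceil n/3\rceil$ edges. Assign each pair in $J$ to a union of two arcs that contains it. Such a union is itself an arc. By (P1) and (P2), the law of its edges has a bounded density with respect to that of independent steps. The variable $W_{ij}$ depends only on the two edges and their relative position, and their distance along the arc is at least $d(i,j)$. So orthogonality bounds each of the three partial sums, and (\ref{wclosed}) follows.

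\subsubsection*{Step 2: Convergence in law}

Fix $t<1$ and $N=\lfloor nt\rfloor$, and put $U_{n,t}=2n^{-1/2}\sum_{j<i<N}W_{ij}$. Under $P$, the terms with $i-j>L$ contribute at most $CL^{-1/2}$ to its second moment. The vectors $(\xi_i,\,2\sum_{l=1}^LW_{i,i-l})$, $i\ge L$, form a centered, stationary, $L$-dependent sequence. Its second component is bounded and is invariant under rotations of the walk, so it is uncorrelated with every edge. We apply the central limit theorem for $L$-dependent sequences and let $L\to\infty$. This shows that, under $P$,
\[
\big(n^{-1/2}S_N,\,U_{n,t}\big)\overset{\rm Law}{\longrightarrow}\mathscr N(0,tI)\otimes\mathscr N(0,t\tau^2).
\]
For each $L$ the truncated sums are bounded in $L^4$, so $U_{n,t}^2$ is uniformly integrable.

Up to a uniform error $o(1)$, the density in (P1) with $k=N$ is a bounded continuous function of $n^{-1/2}S_N$. As the two limits are independent, $U_{n,t}$ also converges to $\mathscr N(0,t\tau^2)$ under $P^\circ$, with uniformly integrable squares. Finally, (\ref{wclosed}) gives
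\[
\limsup_{n\to\infty}E^\circ\big[(n^{-1/2}\Wr_n-U_{n,t})^2\big]\le C(1-t),
\]
and we conclude by letting $t\uparrow1$.
\qed

\end{document}
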